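\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Wu}{Wu}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\dd}{\mathrm d}
\newcommand{\dq}{/\!\!/}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
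\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{The shifted Darboux theorem in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brav, Bussi and Joyce showed that in characteristic zero, a derived scheme with a $k$-shifted symplectic form, $k<0$, is locally in `Darboux form'. We determine how far this remains true over an arbitrary base. The form must be locally exact, which is no longer automatic. For exact forms we prove the Darboux theorem at every point of residue characteristic $0$, or of residue characteristic $p$ with $-k\le 4p-3$. In particular it holds over every commutative ring for $k=-1,\ldots,-5$.

The bound is sharp for every prime. Whenever $-k\ge 4p-2$, the first Steenrod power yields an exact $k$-shifted symplectic derived scheme which is not \'etale locally in Darboux form, nor a shifted critical locus of any kind. For all $k<0$ we construct a closed subscheme whose complement is exactly the set of points with a Darboux chart. For spectral schemes it is always empty, so there the theorem holds for all $k<0$ over any connective $E_\infty$-ring.
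\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Shifted symplectic structures were introduced by Pantev, To\"en, Vaqui\'e and Vezzosi \cite{PTVV}. Many of their applications rest on the Darboux theorem of Brav, Bussi and Joyce \cite[Th.~5.18]{BBJ}, found in another form by Bouaziz and Grojnowski \cite{BG}. It concerns a derived scheme $\bX$ over an algebraically closed field of characteristic zero, with a symplectic form of degree $k<0$. If $k$ is odd, $\bX$ is Zariski locally the critical locus of a function of degree $k+1$ in the lower half of its coordinates. If $k$ is even there is also a quadratic term in the coordinates of degree $k/2$, which is \'etale locally standard. These local models are called \emph{Darboux forms}.

Our purpose is to remove the hypothesis on the base. One condition is plainly necessary: Darboux forms are exact, so the symplectic form must be locally exact. Over a field of characteristic zero this is automatic \cite[Prop.~5.7]{BBJ}. In characteristic $p$ it can fail, for every $k$ (Proposition \ref{nonexact}). So we work with \emph{exact} symplectic structures, the pairs $(\Phi,\phi)$ of \cite{BBJ}, which make sense over any ring.

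The first main result, Theorem \ref{main}, says that over any base, an exact $k$-shifted symplectic derived scheme is Zariski locally in Darboux form near each point whose residue characteristic $p$ satisfies
\begin{equation}
p=0\qquad\text{or}\qquad -k\le 4p-3.
\label{range}
\end{equation}
The chart can be taken minimal at the point. The quadratic term can be made standard \'etale locally, and Zariski locally if $4\mid k$, as in characteristic zero. Condition \eqref{range} always holds when $-5\le k\le -1$, so for these $k$ the theorem is valid over $\Z$ and in characteristic $2$.

The second main result, Theorem \ref{counter}, says that \eqref{range} is optimal. For every prime $p$ and every $k$ with $-k\ge 4p-2$ we give an exact $k$-shifted symplectic derived scheme in characteristic $p$, with six coordinates, which has no \'etale Darboux chart at the origin. It is not even \'etale locally the critical locus of a shifted function, if coordinates of all degrees are allowed in the function. The cause is the homotopy operation dual to the Steenrod power~$P^1$.

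We also describe what is true for all $k<0$. Theorem \ref{main} gives a complete obstruction: there is a canonical closed subscheme $\Wu(\la)$, and a point has a Darboux chart if and only if it lies outside $\Wu(\la)$. Theorem \ref{partial} shows that the coordinates of degrees $0,-1,\ldots,2-2p$ can always be given conjugate momenta, and this too is optimal. Finally, our arguments apply equally to spectral schemes, and there $\Wu(\la)$ is empty. So in spectral algebraic geometry the Darboux theorem holds for all $k<0$ over any connective $E_\infty$-ring, such as the sphere spectrum.

The closest earlier result is due to Fu \cite{Fu}, who treats $k=-1$ over a field of characteristic $p>2$. Fu considers symplectic forms which lift to Antieau's infinitesimal cohomology \cite{An1}, obtains Darboux charts after subtracting a `jet-Frobenius residue' to make the form exact, and proposes $k=-2$ for future work. By Proposition \ref{exactness}, for $k\le-2$ our two theorems settle the Darboux problem for such forms over perfect fields of characteristic $p>2$. We do not address Fu's question of whether moduli spaces of sheaves carry them. In characteristic zero, the theorem of \cite{BBJ} has been extended to Artin stacks by Ben-Bassat, Brav, Bussi and Joyce \cite{BBBJ}, and to families and \'etale charts on stacks by Park~\cite{Park}.

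Several ideas below come from these works. Cutting a cell decomposition in the middle is the method of \cite{BG}. The local models are Park's symplectic pushforwards, and Theorem \ref{partial} is modelled on the pushforward towers of \cite{Park}. That an exact form together with a Lagrangian fibration gives a potential is an observation of Pantev and To\"en, see \cite{Fu,HHR}. Infinitesimal cohomology was brought into the subject in \cite{Fu}. The new ingredient is an analysis of the failure of the second step of the Hodge filtration to be the square of the first. This failure is governed by the homology of Eilenberg--MacLane spaces, which is the origin of~\eqref{range}.

Sections \ref{s2} and \ref{s3} contain background, and the connectivity estimate on which the proofs depend. Section \ref{s4} constructs minimal cell decompositions. The Darboux theorem is proved in \S\ref{s5}, and the counterexamples are in \S\ref{s6}.
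\medskip

\noindent{\bf Conventions.} We work in two settings at once. In the \emph{animated setting}, `ring' means simplicial commutative ring and `scheme' means derived scheme. In the \emph{spectral setting}, they mean connective $E_\infty$-ring and spectral scheme. We fix a base ring $R$, and schemes are locally of finite presentation over $R$. Gradings are homological, so $\pi_i=H^{-i}$, and a module is \emph{$b$-connective} if $\pi_i=0$ for $i<b$. Throughout,
\[
n=-k\ge1\qquad\text{and}\qquad m=\lceil n/2\rceil .
\]
Signs which depend only on degrees and play no role are written $\pm$.

\section{Background from algebra}
\label{s2}

\subsection{Cells and cotangent complexes}

General references are \cite[Ch.~7]{HA} and \cite[Ch.~25]{SAG}. Write $\Sym_B(M)=\bigoplus_j\Sym^j_B(M)$ for the free $B$-algebra on a connective $B$-module $M$. Thus $\Sym^j$ is the derived symmetric power in the animated setting, and $(M^{\ot j})_{h\Sigma_j}$ in the spectral setting. Write $\bL_{A/B}$ for the cotangent complex in the given setting, and $\bL_A=\bL_{A/R}$. We use the following standard facts.
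\begin{itemize}
\item[(A)] $\Sym^j$ commutes with base change and sifted colimits. For a cofibre sequence $M\to M'\to M''$ of connective modules, $\cof(\Sym^jM\to\Sym^jM')$ has a finite filtration with quotients $\Sym^{j-i}M\ot\Sym^iM''$, $1\le i\le j$.
\item[(B)] If $A$ is finitely presented over $R$, then $\pi_0A$ is finitely presented over $\pi_0R$ and $\bL_A$ is perfect. We write $\bT_A$ for its dual.
\item[(C)] \'Etale $B$-algebras are equivalent to \'etale $\pi_0B$-algebras, and $B$-algebra maps out of an \'etale $B$-algebra are the same as maps on $\pi_0$.
\end{itemize}
Given a point $x$ of $\Spec A$ with residue field $\ka$, put
\[
V_i(A/B)=\pi_i(\bL_{A/B}\ot_A\ka),\qquad V(A/B)=\textstyle\bigoplus_iV_i(A/B),\qquad V(A)=V(A/R).
\]
For rings mapping to $A$ we use the same field $\ka$. To \emph{localize} at $x$ is to invert an element of $\pi_0$ which does not vanish at $x$.

\begin{dfn}
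Let $M$ be a connective $B$-module and $s:M[-1]\to B$ a $B$-linear map. Put $B\dq s=\Sym_B(\cof s)\ot_{\Sym_B(B)}B$, where $\Sym_B(B)\to B$ is adjoint to the identity. Maps of $B$-algebras $B\dq s\to A$ are null-homotopies of $M[-1]\to B\to A$, and $\bL_{(B\dq s)/B}\simeq(B\dq s)\ot_BM$. If $M=B[i]^r$ with $i\ge1$, then $s$ is given by $s_1,\ldots,s_r\in\pi_{i-1}B$, and we say that $B\dq s=B\dq(s_1,\ldots,s_r)$ is obtained by attaching $r$ \emph{cells of degree} $i$.

An $R$-algebra is of \emph{standard form of height} $\le j$ if it is the last term of a sequence $B_0\to\cdots\to B_j$, where $B_0$ is \'etale over $\Sym_R(R^{r_0})$ and $B_i$ is obtained from $B_{i-1}$ by attaching $r_i<\infty$ cells of degree $i$.
\end{dfn}

If $B$ is of standard form of height $\le j$, then it is finitely presented, $\bL_B$ has Tor-amplitude in $[0,j]$, and $\dim V_i(B)\le r_i$. Every \'etale $B$-algebra is the base change of an \'etale $B_0$-algebra, by (C) and \cite[Tag 04D1]{Stacks}. So it is again of standard form, with the same $r_i$.

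\subsection{The Hodge filtration}

For a map of rings $B\to A$, let $F^\star=F^\star(A/B)$ be its Hodge-filtered infinitesimal cohomology, without completion. This is the initial filtered $B$-algebra with a map from $A$ to $\gr^0$. It is due to Antieau, see \cite[\S9]{An1} for the animated setting and \cite[\S2]{An3} for the spectral setting. We need only the following.
\begin{itemize}
\item[(F1)] $F^\star$ is a decreasingly filtered $E_\infty$-$B$-algebra, functorial in $B\to A$, with $F^0=B$ and $\gr^0=A$. Hence $F^1=\fib(B\to A)$.
\item[(F2)] The graded algebra $\gr^\star$ is $\Sym_A^\star(\bL_{A/B}[-1])$, and the boundary map $\gr^0\to\gr^1[1]$ is the universal derivation $\dd:A\to\bL_{A/B}$.
\item[(F3)] There is a natural $A$-linear norm map $\Nm:\gr^2\to\gr^1\ot_A\gr^1$. If $\tau$ exchanges the factors then $\tau\circ\Nm\simeq\Nm$, and the product $\gr^1\ot_A\gr^1\to\gr^2$ followed by $\Nm$ is $1+\tau$.
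\end{itemize}
In the animated setting, $F^\star$ maps to the Hodge-filtered derived de Rham algebra \cite{An1}. This map is an equivalence on $\gr^0$ and $\gr^1$, and $\Nm$ is the induced map $\gr^2\to\Lambda^2\bL_{A/B}[-2]$ followed by antisymmetrization.

\begin{dfn}
Let $K(A/B)$ be the cofibre of the product $F^1\ot_BF^1\to F^2$.
\end{dfn}

Multiplication maps the fibre sequence $F^1\ot_BF^1\to F^1\to A\ot_BF^1$ to the fibre sequence $F^2\to F^1\to\gr^1$, and is the identity on the middle terms. Therefore
\begin{equation}
K(A/B)\simeq\fib\bigl(A\ot_BF^1\longrightarrow\bL_{A/B}[-1]\bigr),
\label{Kfib}
\end{equation}
where the map is the $A$-linear extension of the one induced by $\dd$. In particular $K(A/B)$ is naturally an $A$-module, and it commutes with base change in $B$.

\subsection{A connectivity estimate}

Let $A$ be a ring. In the animated setting, let $\ell$ be a prime such that all smaller primes are invertible in $\pi_0A$. In the spectral setting, let $\ell$ be any prime or $\infty$. Thus $\ell=2$ is always allowed. For $b\ge1$ put
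\[
c(b)=\min(2b,\,b+2\ell-2)\ge b+1 .
\]

\begin{lem}
\label{sym}
If $M$ is a $b$-connective $A$-module with $b\ge1$, then $\Sym^{\ge2}_A(M)$ is $c(b)$-connective.
\end{lem}

\begin{proof}
In the spectral setting $\Sym^jM$ is $jb$-connective. In the animated setting, $\Sym_\Z(\Z[b])$ is the monoid ring of the infinite symmetric product of the sphere $S^b$. So the Dold--Thom theorem \cite{DT} gives
\begin{equation}
\Sym_\Z(\Z[b])\simeq C_*\bigl(K(\Z,b);\Z\bigr).
\label{doldthom}
\end{equation}
The summands $\Sym^0$ and $\Sym^1$ account for the homology in degrees $\le b$. For $b<i<2b$ the group $H_i(K(\Z,b);\Z)$ is finite, and its $q$-primary part is zero if $i<b+2q-2$, see \cite{Cartan}. As $A$ is an algebra over $\Z[1/(\ell-1)!]$, the lemma follows for $M=A[b]$. It then follows for $M=A[b]^r$, because the terms of $\Sym_A(A[b])^{\ot r}$ involving two different factors are $2b$-connective. A general $M$ is a sifted colimit of such modules.
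\end{proof}

In the spectral setting, part (a) of the next result is Lurie's Hurewicz theorem for the cotangent complex \cite[\S7.4.3]{HA}.

\begin{prop}
\label{conn}
Let $a,b\ge1$.
\begin{itemize}
\item[\bf(a)] If $\cof(B\to A)$ is $b$-connective, then $K(A/B)$ is $(c(b)-1)$-connective.
\item[\bf(b)] Let $B\to C\to A$ be maps with $\cof(B\to C)$ $a$-connective and $\cof(C\to A)$ $b$-connective. Then the cofibre of $K(C/B)\to K(A/B)$ is $(e-1)$-connective, where $e=\min(a+b,c(b))$.
\end{itemize}
\end{prop}

\begin{proof}
For an augmented $A$-algebra $S$ with augmentation ideal $J(S)$, put
\[
G(S)=\fib\bigl(J(S)\xrightarrow{\ \dd\ }A\ot_S\bL_{S/A}\bigr).
\]
The functor $G$ preserves geometric realizations. If $S=\Sym_A(M)$ then the map is a retraction of $\Sym^{\ge1}_A(M)$ onto $M$. So $G(\Sym_AM)\simeq\Sym_A^{\ge2}M$, naturally in~$M$.

In the situation of (b), take $S=A\ot_BC$ and $S'=A\ot_BA$, augmented by multiplication. Then $J(S)\simeq A\ot_B\cof(B\to C)$, and by base change \eqref{Kfib} gives
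\[
G(S)\simeq A\ot_CK(C/B)[1],\qquad G(S')\simeq K(A/B)[1].
\]
Take the bar resolutions of $S$ and $S'$ by free augmented algebras. In simplicial degree $q$ the map between them is $\Sym_A(M_q\to M'_q)$, where $M_q\to M'_q$ is obtained from $J(S)\to J(S')$ by applying $\Sym^{\ge1}_A$ $q$ times. By (A), Lemma \ref{sym} and induction on $q$, the module $M_q$ is $a$-connective and $M''_q=\cof(M_q\to M'_q)$ is $b$-connective. The cofibre of $\Sym^{\ge2}M_q\to\Sym^{\ge2}M'_q$ is built from the modules $\Sym^iM_q\ot\Sym^jM''_q$ with $j\ge1$ and $i+j\ge2$. These are $(a+b)$-connective if $i\ge1$, and $c(b)$-connective if $i=0$. Passing to realizations, we find that the cofibre of $A\ot_CK(C/B)\to K(A/B)$ is $(e-1)$-connective.

Taking $C=B$ and $a$ large proves (a). Applying (a) to $B\to C$ with $\ell=2$ shows that $K(C/B)$ is $a$-connective. So $K(C/B)\to A\ot_CK(C/B)$ has $(a+b)$-connective cofibre, and (b) follows.
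\end{proof}

\begin{cor}
\label{hur}
{\bf(a)} If $\cof(B\to A)$ is $b$-connective with $b\ge1$, then $\bL_{A/B}$ is $b$-connective and $\pi_0A\ot_{\pi_0B}\pi_{b-1}F^1(A/B)\cong\pi_b\bL_{A/B}$.

\noindent{\bf(b)} Let $C=B\dq(s_1,\ldots,s_r)$ with $s_i\in\pi_{b-1}B$. The tautological null-homotopies lift the $s_i$ to classes $\si_i\in\pi_{b-1}F^1(C/B)$. These generate this group over $\pi_0B$, and map to a basis of the free $C$-module $\bL_{C/B}[-1]$.

\noindent{\bf(c)} Let $B\to A$ be a map of finitely presented $R$-algebras which is surjective on $\pi_0$, and $1\le j\le\infty$. Suppose $V_i(A/B)=0$ at $x$ for all $i\le j$. Then after localizing $B$ at $x$, the cofibre of $B\to A$ is $(j+1)$-connective.
\end{cor}

\begin{proof}
Part (a) follows from \eqref{Kfib}, since $K(A/B)$ is $b$-connective.

In (b), put $N=B[b-1]^r$. Then $C=B\ot_{\Sym N}B$, so $F^1(C/B)=B\ot_{\Sym N}\Sym^{\ge1}N$. The module $\Sym^{\ge1}N$ is $(b-1)$-connective, and its $\pi_{b-1}$ is generated over $\pi_0\Sym N$ by $\pi_{b-1}N$. This is clear if $b=1$, and follows from Lemma \ref{sym} otherwise. Also $\bL_{C/B}[-1]\simeq C\ot_BN$.

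In (c), $\bL_{A/B}$ is perfect, so after localizing it is $(j+1)$-connective. The kernel $J$ of $\pi_0B\to\pi_0A$ is finitely generated, and $J/J^2=0$ by (a) with $b=1$. So after localizing again $\pi_0B\cong\pi_0A$. Now (a) gives $\pi_{b-1}F^1=0$ for $1\le b\le j$, by induction on~$b$.
\end{proof}

\section{Background from shifted symplectic geometry}
\label{s3}

\subsection{Exact symplectic structures}

For a map $B\to A$ put
\[
\cE(A/B)=\cof(\dd:A\to\bL_{A/B})\simeq(F^0/F^2)[1].
\]
Then $\cE(B/B)=B[1]$, and there is a natural fibre sequence $B[1]\to\cE(A/B)\to F^2[2]$. It gives an exact sequence
\begin{equation}
\pi_{n-1}B\longrightarrow\pi_n\cE(A/B)\xrightarrow{\ \partial\ }\pi_{n-2}F^2(A/B)\longrightarrow\pi_{n-2}B .
\label{les}
\end{equation}
For $R\to B\to A$, the transitivity sequence of cotangent complexes gives a fibre sequence, natural in $A$,
\begin{equation}
A\ot_B\bL_B\longrightarrow\cE(A/R)\longrightarrow\cE(A/B).
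\label{trans}
\end{equation}
We write $\la_B$ for the image in $\pi_n\cE(A/B)$ of $\la\in\pi_n\cE(A/R)$. The \emph{Hessian} is the natural map
\[
h:\cE(A/B)\longrightarrow F^2[2]\longrightarrow\gr^2[2]\xrightarrow{\ \Nm\ }\bL_{A/B}\ot_A\bL_{A/B}.
\]
Its values are graded antisymmetric by (F3). We regard $1$-forms $\theta\in\pi_*\bL_{A/B}$ as classes in $\pi_*\cE(A/B)$. The boundary maps $\gr^i\to\gr^{i+1}[1]$ of a filtered algebra form a derivation on homotopy groups, so for $a\in\pi_*A$ we have
\begin{equation}
h(a\theta)=\pm\,\dd a\ot\theta\pm\theta\ot\dd a\pm a\,h(\theta).
\label{leibniz}
\end{equation}

\begin{dfn}
Let $A$ be finitely presented over $R$, and $\la\in\pi_n\cE(A/R)$. At a point $x$, the Hessian $h(\la)$ is an element of $\bigoplus_iV_i(A)\ot V_{n-i}(A)$, so it defines a map $h^\sharp:V(A)^*\to V(A)$. We call $\la$ \emph{nondegenerate} at $x$ if $h^\sharp$ is bijective. This is an open condition. If it holds at all points, $\la$ is an \emph{exact $k$-shifted symplectic structure}.

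On a scheme $\bX$, such a structure is a class in $\pi_n\cof\bigl(\Gamma(\mathcal O_{\bX})\to\Gamma(\bL_{\bX})\bigr)$ which is nondegenerate at all points.
\end{dfn}

If $\la$ is nondegenerate at $x$ and $v_i=\dim V_i(A)$, then $v_i=v_{n-i}$. In particular $v_i=0$ for $i>n$.

\subsection{Comparison with closed forms}

Here we work in the animated setting. Let $\widehat\dR(A)$ be the Hodge-completed derived de Rham complex of $A$ over $R$. As in \cite{PTVV}, a \emph{closed $2$-form of degree} $k$ is a class $\omega\in\pi_{n-2}F^2\widehat\dR(A)$, and it is \emph{symplectic} if it induces an equivalence $\bT_A\to\bL_A[k]$. Since $\cE(A/R)\simeq(\widehat\dR/F^2\widehat\dR)[1]$, each $\la\in\pi_n\cE(A/R)$ has a boundary $\dd\la$. This is a closed $2$-form with underlying pairing $h(\la)$. We call $\omega$ \emph{exact} if $\omega=\dd\la$ for some $\la$, that is, if $\omega$ maps to zero in $\pi_{n-2}\widehat\dR(A)$.

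Over an algebraically closed field of characteristic zero, $\la$ is a pair $(\Phi,\phi)$ as in \cite[Prop.~5.7]{BBJ}, and that result says that all closed $2$-forms of negative degree are locally exact. In characteristic $p$, Fu \cite{Fu} defines an \emph{infinitesimal structure} on $\omega$ to be a lift to the completion $\widehat F^2(A/R)$.

\begin{prop}
\label{exactness}
Let $R$ be a perfect field of characteristic $p>2$, let $A$ be finitely presented, and let $k\le-2$. A closed $2$-form of degree $k$ on $\Spec A$ has an infinitesimal structure if and only if it is exact.
\end{prop}

\begin{proof}
There is a fibre sequence $\cE(A/R)[-2]\to\widehat F^2\to\widehat F^0$, so it is enough to show that $\pi_{n-2}\widehat F^2\to\pi_{n-2}\widehat F^0$ is zero. By \cite[Th.~1.1]{Fu}, $\widehat F^0$ is the derived inverse limit of $\pi_0A$ along Frobenius. This settles $n\ge3$. If $n=2$, an element of the image is a sequence $(a_i)$ in $\pi_0A$ with $a_{i+1}^p=a_i$ and $a_0=0$. All $a_i$ lie in the nilradical, which is nilpotent, so $a_i=a_{i+j}^{p^j}=0$ for $j\gg0$.
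\end{proof}

\section{Local models for schemes}
\label{s4}

The next theorem is \cite[Th.~4.1]{BBJ} for a general base and a general point. The proof is the same in outline.

\begin{thm}
\label{cells}
Let $A$ be finitely presented over $R$, $x\in\Spec A$, $v_i=\dim V_i(A)$, and $N\ge0$. After localizing $A$ at $x$ there is a sequence $B_0\to\cdots\to B_N\to A$ such that
\begin{itemize}
\item[\bf(i)] $B_0$ is \'etale over $\Sym_R(R^{v_0})$, and $B_j$ is obtained from $B_{j-1}$ by attaching $v_j$ cells of degree $j$;
\item[\bf(ii)] $\cof(B_j\to A)$ is $(j+1)$-connective, and $V_i(B_j)\to V_i(A)$ is bijective for $i\le j$.
\end{itemize}
\end{thm}

It follows that $V(A/B_j)\cong\bigoplus_{i>j}V_i(A)$. Different choices are compared by the next lemma.

\begin{lem}
\label{lift}
Let $j\ge1$, let $B'$ be of standard form of height $\le j$, and let $B\to A$ be a map of $R$-algebras with $(j+1)$-connective cofibre. Then every $R$-algebra map $B'\to A$ factors through $B$.
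\end{lem}

\subsection{Proofs of Theorem \ref{cells} and Lemma \ref{lift}}

Choose $v_0$ elements of $\pi_0A$ whose differentials are a basis of $V_0(A)$. The resulting map $\Sym_R(R^{v_0})\to A$ is unramified at $x$ on $\pi_0$. Zariski locally, an unramified morphism is a closed immersion followed by an \'etale morphism \cite[Cor.~18.4.7]{EGA}. With (C), this gives $B_0\to A$.

Suppose $B_{j-1}$ has been constructed. By Corollary \ref{hur}(a), there are $v_j$ classes in $\pi_{j-1}F^1(A/B_{j-1})$ which map to a basis of $V_j(A/B_{j-1})\cong V_j(A)$. Each consists of a class in $\pi_{j-1}B_{j-1}$ and a null-homotopy of its image in $A$. So they define $B_j$ and a map $B_j\to A$, with $V_i(A/B_j)=0$ for $i\le j$. For $i\le j$ the map $V_i(B_j)\to V_i(A)$ is therefore surjective, and it is bijective as $\dim V_i(B_j)\le v_i$. By Corollary \ref{hur}(c), after localizing $\cof(B_j\to A)$ is $(j+1)$-connective. The inverted element lifts to $\pi_0B_0$, so we may localize the whole sequence. This proves Theorem~\ref{cells}.

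In Lemma \ref{lift} we have $\pi_0B\cong\pi_0A$. So the free generators of $B'$ lift to $B$, and then $B'_0$ lifts by (C). The obstruction to extending a lift over a cell of degree $i\le j$ lies in $\pi_{i-1}F^1(A/B)$, which is zero.\qed

\section{A Darboux theorem over an arbitrary base}
\label{s5}

Sections \ref{s51} and \ref{s52} define the local models and show that they are symplectic. Section \ref{s53} defines the obstruction. The Darboux theorem is stated in \S\ref{s54} and proved in \S\ref{s55}.

\subsection{Symplectic pushforwards and critical loci}
\label{s51}

Over $\mathbb C$ the next construction is due to Park \cite{Park}.

\begin{dfn}
\label{push}
Let $B\to C$ be a map of finitely presented $R$-algebras, where $\bL_B$ has Tor-amplitude in $[0,n]$, so that $\bT_B[n]$ is connective. Let $\nu\in\pi_n\cE(C/B)$, and fix a point of $\Omega^{\infty+n}\cE(C/B)$ representing it. Its boundary in \eqref{trans} is a $C$-linear map $\mu:C\ot_B\bT_B[n-1]\to C$. Put
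\[
D=D(B,C,\nu)=C\dq\mu .
\]
For a $C$-algebra $A$, a null-homotopy of $\mu$ over $A$ is the same as a lift of $\nu$. Thus
\begin{equation}
\operatorname{Map}_C(D,A)\simeq\fib_\nu\bigl(\Omega^{\infty+n}\cE(A/R)\to\Omega^{\infty+n}\cE(A/B)\bigr).
\label{univ}
\end{equation}
Write $\la_\nu\in\pi_n\cE(D/R)$ for the universal lift.

If $C=B$, then $\nu$ is a function $f\in\pi_{n-1}B$ and $\mu=\pm\dd f$. We then write $(\Crit(B,f),\la_f)$ for $(D,\la_\nu)$, and call it a \emph{critical locus}.
\end{dfn}

This construction commutes with \'etale base change in $B$. The algebra $D$ is finitely presented, with $\bL_{D/C}\simeq D\ot_B\bT_B[n]$. Hence
\begin{equation}
\dim V_i(D)\le\dim V_i(C)+\dim V_{n-i}(B).
\label{count}
\end{equation}

\begin{lem}
\label{recog}
Let $B\to C\to A$ be maps of finitely presented $R$-algebras which are surjective on $\pi_0$, where $\bL_B$ has Tor-amplitude in $[0,n-1]$. Let $\la\in\pi_n\cE(A/R)$ be nondegenerate at $x$. Suppose that $\la_B$ is the image of some $\nu\in\pi_n\cE(C/B)$, and that
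\begin{equation}
\dim V_i(C)+\dim V_{n-i}(B)=\dim V_i(A)\quad\text{for all $i$.}
\label{counthyp}
\end{equation}
Then after localizing $B$ at $x$, we have $(A,\la)\simeq(D(B,C,\nu),\la_\nu)$.
\end{lem}

\begin{proof}
By \eqref{univ} there is a map $g:D\to A$ with $g_*\la_\nu=\la$. As the Hessian is natural, $h^\sharp:V(A)^*\to V(A)$ factors through $V(D)\to V(A)$. So $V(D)\to V(A)$ is surjective, and it is bijective by \eqref{count} and \eqref{counthyp}. Thus $V(A/D)=0$, and by Corollary \ref{hur}(c) $g$ is an equivalence after localizing $D$. Since $\bT_B[n]$ is $1$-connective, $\pi_0B\to\pi_0D$ is surjective, so this localization comes from $B$.
\end{proof}

\begin{prop}
\label{crit}
Every critical locus $D=\Crit(B,f)$ is exact symplectic. At each point, $\Lambda=\ker(V(D)\to V(D/B))$ has half the dimension of $V(D)$, and $h^\sharp(\Lambda^\perp)=\Lambda$, where $\Lambda^\perp\subset V(D)^*$ is the annihilator of $\Lambda$.
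\end{prop}

\begin{proof}
Write $\la=\la_f$. The spaces $V(B)$ and $V(D/B)$ have the same dimension. By the long exact sequence, both $\dim\Lambda$ and $\dim V(D)/\Lambda$ equal this number minus the rank of the connecting map. As $\la_B$ comes from $f$, \eqref{les} gives $\partial\la_B=0$. So $h(\la_B)=0$, which means that $h^\sharp(\Lambda^\perp)\subset\Lambda$. It remains to show that
\begin{equation}
\dim h^\sharp(\Lambda^\perp)\ge\dim\Lambda .
\label{ineq}
\end{equation}
For then $\Lambda^\perp$ is isotropic for the graded antisymmetric form $h(\la)$ on $V(D)^*$, and pairs perfectly with $V(D)^*/\Lambda^\perp$, so the form is nondegenerate.

For a connective $D$-module $M$, consider the trivial square-zero extension $D\oplus M$. The projection to $M$ is a derivation, and the projection to $D$ is a ring map. They give maps $\bL_{D\oplus M}\to M$ and $\bL_{D\oplus M}\to\bL_D$. Applying these to the two factors of the Hessian defines $\gamma_M:\cE(D\oplus M/R)\to M\ot_D\bL_D$. If $\delta_v:D\to D\oplus M$ is the section given by $v:\bL_D\to M$, then by naturality
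\begin{equation}
\gamma_M(\delta_{v*}\la)=(v\ot1)\,h(\la).
\label{contract}
\end{equation}
The section $\delta_0$ induces $j_M:M\ot_D\bL_D\to\bL_{D\oplus M}\to\cE(D\oplus M/R)$. The composite $\gamma_Mj_M$ is a natural endomorphism of the functor $M\mapsto M\ot_D\bL_D$ from connective modules to spectra, which preserves colimits. For $M=D$ it is $\pm1$ on each homotopy group, by \eqref{leibniz}. Hence it is an equivalence for all $M$.

Take $M=\ka[i]$ with $0\le i\le n$. Let $\beta\in V_{n-i}(B)=\pi_n(M\ot_B\bL_B)$ have image $\bar\beta\in\Lambda$. By \eqref{univ} and \eqref{trans}, the $B$-algebra sections of $D\oplus M\to D$ form a torsor under $\Omega^{\infty+n}(M\ot_B\bL_B)$. Translating $\delta_0$ by $\beta$ gives a section $\delta_v$ such that $v$ factors through $\bL_{D/B}$ and $\delta_{v*}\la=\delta_{0*}\la+j_M(\bar\beta)$. So $v\in\Lambda^\perp$, and \eqref{contract} gives $h^\sharp(v)=\gamma_Mj_M(\bar\beta)$. Since $\gamma_Mj_M$ is injective and the classes $\bar\beta$ span $\Lambda$, this proves \eqref{ineq}.
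\end{proof}

\subsection{Darboux forms}
\label{s52}

\begin{dfn}
\label{darb}
Let $B$ be of standard form of height $\le m-1$, with numbers of generators $r_0,\ldots,r_{m-1}$. If $n$ is odd, a \emph{Darboux form} is a critical locus $(\Crit(B,f),\la_f)$ for such a $B$.

Suppose $n=2m$ is even, and put $\ep=(-1)^{m-1}$. Let $C=B\dq(s_1,\ldots,s_r)$ with $s_i\in\pi_{m-1}B$, and let $\si_i\in\pi_{m-1}F^1(C/B)$ be as in Corollary \ref{hur}(b). Let $Q=(q_{ij})$ be an $r\times r$ matrix over $\pi_0B$ such that $Q+\ep Q^t$ is invertible, and let $\nu\in\pi_n\cE(C/B)$ satisfy
\begin{equation}
\partial\nu=\textstyle\sum_{i,j}q_{ij}\,\si_i\si_j\qquad\text{in $\pi_{n-2}F^2(C/B)$.}
\label{quad}
\end{equation}
Then $(D(B,C,\nu),\la_\nu)$ is a \emph{Darboux form}. It is \emph{split} if
\[
\partial\nu=\textstyle\sum_{i=1}^u\si_i\si_{u+i}\ \ (r=2u),\qquad\text{or}\qquad
\partial\nu=\sum_{i=1}^u\si_i\si_{u+i}+\si_r^2\ \ (r=2u+1).
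\]
A Darboux form $D$ is \emph{minimal} at $x$ if $\dim V_i(D)=r_i$ for $i<m$, and also $\dim V_m(D)=r$ when $n$ is even.
\end{dfn}

By \eqref{les}, a class $\nu$ satisfying \eqref{quad} exists exactly when the `master equation' $\sum q_{ij}s_is_j=0$ holds in $\pi_{n-2}B$, and it is unique up to adding a function $f\in\pi_{n-1}B$. If $e_i$ is the basis of $\bL_{C/B}$ given by the $\si_i$, then (F3) gives
\begin{equation}
h(\nu)=\pm\textstyle\sum_{i,j}(q_{ij}+\ep q_{ji})\,e_i\ot e_j .
\label{hessnu}
\end{equation}

\begin{rem}
Over a field of characteristic zero these are the models of \cite[\S5.3]{BBJ}, see \cite{BG}, \cite[Rem.~2.15]{JS} and \cite{Park}. The generators of $B$ are the position variables, those of $C$ over $B$ are the variables of middle degree, and $\bT_B[n]$ supplies the momenta. For $k\equiv2\bmod4$, Darboux forms with $Q$ diagonal are called weak in \cite{BBJ}, and split ones correspond to strong Darboux forms. In general rings have no cdga presentations, so we take the intrinsic description as the definition.
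\end{rem}

\begin{prop}
\label{split}
Let $n$ be even, $(D,\la_\nu)$ be a Darboux form, and $x\in\Spec D$ have residue characteristic $p\ge0$.
\begin{itemize}
\item[\bf(a)] After replacing $B$ by an \'etale neighbourhood of $x$ and making a linear change of the $s_i$, the Darboux form is split. A Zariski neighbourhood suffices if $4\mid n$ and $p\ne2$, and also if $n=4$ in the animated setting. The rank $r$ is even unless $n\equiv2\bmod4$ and $p\ne2$.
\item[\bf(b)] If it is split and $r=2u$, then after localizing at $x$ it is a critical locus $\Crit(B',f)$, where $B'=B\dq(s_1,\ldots,s_u)$.
\item[\bf(c)] $\la_\nu$ is nondegenerate at $x$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $O$ be the local ring of $\pi_0B$ at $x$, and $O^{\rm sh}$ its strict henselization. Matrix identities over $O$ or $O^{\rm sh}$ spread out to Zariski or \'etale neighbourhoods respectively. Put $H=Q+\ep Q^t$. As $\si_j\si_i=\ep\si_i\si_j$, we can add any matrix $N-\ep N^t$ to $Q$ without changing \eqref{quad}. An invertible linear change of the $s_i$ leaves $C$ unchanged and transforms $Q$ by congruence.

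If $p\ne2$ we may take $Q=H/2$. If $\ep=-1$, then $H$ is alternating and has a symplectic basis over $O$. If $\ep=1$, then $H$ can be diagonalized over $O$. Units of $O^{\rm sh}$ are squares, so over $O^{\rm sh}$ all such forms of rank $r$ are equivalent.

Let $p=2$. The diagonal entries of $H$ are not units, so over $O$ it is an orthogonal sum of invertible $2\times2$ blocks. Hence $r$ is even, and after rescaling, \eqref{quad} is a sum of terms $a\si^2+\si\si'+a'\si'^2$. For any $t$, such a term is represented by the matrix
\[
\begin{pmatrix}a&1+t\\-\ep t&a'\end{pmatrix}.
\]
Its determinant $aa'+\ep t(1+t)$ is a separable polynomial over the residue field, so it has a root $t\in O^{\rm sh}$. One of $t$, $1+t$ is a unit, so the matrix is then a column times a row. This writes our term as a product of two linear forms in $\si,\si'$. Their determinant is $1+t+\ep t$, which is a unit, as required.

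If $n=4$ in the animated setting, then $\si^2=0$ for all $\si\in\pi_1F^1$, so the form is already split over $O$. To see this, it is enough to consider the universal case $\Sym_\Z(\Z[1])=\Z\oplus\Z[1]\to\Z$. There $F^1\to\gr^1$ is an equivalence, so $F^2=0$.

(b) For $i\le u$ the class $\si_i$ comes from $F^1(B'/B)$. Its image in $F^1(C/B')$ therefore comes from $F^1(B'/B')=0$. So by \eqref{les}, the image of $\nu$ in $\pi_n\cE(C/B')$ comes from some $f\in\pi_{n-1}B'$. By \eqref{hessnu}, $\nu$ is nondegenerate over $B$. Apply Lemma \ref{recog} over the base ring $B$, to the maps $B'=B'\to C$. After localizing, it shows that $(C,\nu)$ is the universal $B'$-algebra with a lift of $f$ from $\cE(-/B')$ to $\cE(-/B)$. Now $D$ is the universal $C$-algebra with a further lift to $\cE(-/R)$. So $(D,\la_\nu)$ has the universal property \eqref{univ} of $(\Crit(B',f),\la_f)$.

(c) If $r$ is even, this follows from (a), (b) and Proposition \ref{crit}. If $r$ is odd, then $\ep=1$, and we may assume that $2$ is invertible in $\pi_0B$. Let $S=\Sym_R(R[m])$, which is obtained from $R$ by attaching one cell along zero, with class $\si_0$. By \eqref{les} there is $\nu_0\in\pi_n\cE(S/R)$ with $\partial\nu_0=\si_0^2$. As $\nu_0$ is defined over $R$, \eqref{univ} shows that $(D\ot_RS,\la_\nu+\nu_0)$ is the Darboux form given by $(B,C\ot_RS,\nu+\nu_0)$, which has even rank. Its Hessian is thus nondegenerate, and it is the direct sum of $h(\la_\nu)$ and $h(\nu_0)$.
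\end{proof}

\subsection{The Wu locus}
\label{s53}

\begin{dfn}
Let $A$ be finitely presented and $\la\in\pi_n\cE(A/R)$. A \emph{skeleton} of $A$ is a map $B\to A$ with $m$-connective cofibre, where $B$ is of standard form of height $\le m-1$. The \emph{Wu class}
\[
w_B(\la)\in\pi_{n-2}K(A/B)
\]
is the image of $\partial\la_B\in\pi_{n-2}F^2(A/B)$.
\end{dfn}

Skeleta exist locally by Theorem \ref{cells}. The name is suggested by the Wu classes of a manifold, which likewise record how Steenrod operations meet a duality pairing.

\begin{lem}
The annihilator of $w_B(\la)$ in $\pi_0A$ is independent of $B$, and commutes with \'etale base change in $A$.
\end{lem}

\begin{proof}
If $m=1$, then $K(A/B)$ is $1$-connective and $n\le2$, so $w_B(\la)=0$. Let $m\ge2$. Given two skeleta, Lemma \ref{lift} gives a map $B'\to B$ over $A$. The induced $A$-linear map $K(A/B')\to K(A/B)$ sends $w_{B'}(\la)$ to $w_B(\la)$. By symmetry the annihilators agree.

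Since $\pi_0B\cong\pi_0A$, every \'etale $A$-algebra has the form $\tilde A=A\ot_B\tilde B$ with $\tilde B$ \'etale over $B$. Then $\tilde B$ is a skeleton of $\tilde A$, and $K(\tilde A/\tilde B)\simeq K(A/B)\ot_A\tilde A$. Finally, the annihilator of an element commutes with flat base change.
\end{proof}

So on a scheme $\bX$ with an exact symplectic structure $\la$ these ideals glue. They define a closed subscheme $\Wu(\la)$ of the classical truncation $t_0(\bX)$, the \emph{Wu locus}, which is compatible with \'etale pullback.

\subsection{The Darboux theorem}
\label{s54}

The following is our first main result. It is proved in \S\ref{s55}.

\begin{thm}
\label{main}
Let $\bX$ be a scheme over an arbitrary ring $R$, with an exact $k$-shifted symplectic structure $\la$ for $k<0$. Let $x\in\bX$ have residue characteristic $p\ge0$.
\begin{itemize}
\item[\bf(i)] The following are equivalent:
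\begin{itemize}
\item[\rm(a)] $x\notin\Wu(\la)$;
\item[\rm(b)] some Zariski open neighbourhood of $x$ in $(\bX,\la)$ is equivalent to a Darboux form which is minimal at $x$;
\item[\rm(c)] some \'etale neighbourhood of $x$ in $(\bX,\la)$ is equivalent to a Darboux form.
\end{itemize}
\item[\bf(ii)] In the animated setting, these conditions hold if $p=0$ or $-k\le4p-3$. In the spectral setting they always hold.
\item[\bf(iii)] If they hold and $k$ is even, then some \'etale neighbourhood of $x$ is equivalent to a split Darboux form, minimal at $x$. A Zariski neighbourhood suffices if $4\mid k$ and $p\ne2$, and also if $k=-4$ in the animated setting.
\end{itemize}
\end{thm}

When these conditions hold, Proposition \ref{split} shows that $(\bX,\la)$ is a critical locus \'etale locally at $x$, unless the virtual dimension $\sum_i(-1)^i\dim V_i$ is odd. That can happen only if $k\equiv2\bmod4$ and $p\ne2$.

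Since Darboux forms are exact, we obtain the following statement for closed forms. Together with \cite[Prop.~5.7]{BBJ}, it recovers \cite[Th.~5.18]{BBJ}.

\begin{cor}
Let $\omega$ be a $k$-shifted symplectic form on a derived scheme $\bX$ over $R$, and suppose \eqref{range} holds at $x$. Then $(\bX,\omega)$ is equivalent near $x$ to $(\Spec D,\dd\la)$ for a Darboux form $(D,\la)$ if and only if $\omega$ is exact near $x$.
\end{cor}

For $k=-1,-2$ in the animated setting, $B$ is a smooth $R$-algebra, and Definition \ref{darb} gives:

\begin{cor}
Let $R$ be any ordinary commutative ring, and $\bX$ an exact $k$-shifted symplectic derived $R$-scheme. If $k=-1$, then $\bX$ is Zariski locally the derived critical locus of a function on a smooth $R$-scheme. If $k=-2$, then $t_0(\bX)$ is Zariski locally the zero locus of a section $s$ of a vector bundle $E$ on a smooth $R$-scheme, where $E$ has a quadratic form $Q$ with nondegenerate polar form and $Q(s)=0$.
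\end{cor}

Outside the range \eqref{range}, part of the Darboux theorem survives at every point.

\begin{thm}
\label{partial}
In the animated setting, let $(\bX,\la)$, $x$ and $p>0$ be as in Theorem \ref{main}, with $k<0$ arbitrary. Let $0\le j\le2p-2$ and $2j<n$. Then a Zariski open neighbourhood of $x$ is equivalent to $(D(B,C,\nu),\la_\nu)$, where $B$ is of standard form of height $\le j$, the ring $C$ is obtained from $B$ by attaching cells of degrees $j+1,\ldots,n-j-1$, and $\nu$ is an exact symplectic structure on $C$ over $B$.
\end{thm}

\subsection{Proofs of Theorems \ref{main} and \ref{partial}}
\label{s55}

Choose an affine neighbourhood $\Spec A$ of $x$, and $B_0\to\cdots\to B_n\to A$ as in Theorem \ref{cells}. Recall that $v_i=v_{n-i}$. In Steps 1--3 we use the skeleton $B=B_{m-1}$, and write $F^i=F^i(A/B)$. Note that $F^1$ is $(m-1)$-connective, so $F^1\ot_BF^1$ is $(2m-2)$-connective.
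\smallskip

\noindent{\bf Step 1: condition (a) holds under the hypotheses of (ii).}

\noindent In the spectral setting take $\ell=\infty$. In the animated setting take $\ell=p$ if $p>0$, and any prime with $n\le4\ell-3$ if $p=0$. Then localize at $x$ so that the primes below $\ell$ are invertible. The inequality $n\le4\ell-3$ is equivalent to $n-m=\lfloor n/2\rfloor\le2\ell-2$. Hence
\[
c(m)=\min(2m,\,m+2\ell-2)\ge n .
\]
By Proposition \ref{conn}(a), $K(A/B)$ is $(n-1)$-connective, so $w_B(\la)=0$.
\smallskip

\noindent{\bf Step 2: (a) implies (b) when $k$ is odd.}

\noindent After localizing, $w_B(\la)=0$, so $\partial\la_B$ comes from $\pi_{n-2}(F^1\ot_BF^1)$. This group is zero, as $n-2=2m-3$. By \eqref{les}, $\la_B$ comes from some $f\in\pi_{n-1}B$. For each $i$, exactly one of $i$ and $n-i$ is at most $m-1$. So $\dim V_i(B)+\dim V_{n-i}(B)=v_i$. Lemma \ref{recog} with $C=B$ now gives $(A,\la)\simeq(\Crit(B,f),\la_f)$ after localizing. This Darboux form is minimal at $x$ by construction.
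\smallskip

\noindent{\bf Step 3: (a) implies (b) when $k$ is even.}

\noindent Put $C=B_m=B\dq(s_1,\ldots,s_r)$, with $r=v_m$. As in Step 2, after localizing, $\partial\la_B$ comes from
\[
\pi_{2m-2}(F^1\ot_BF^1)\cong\pi_{m-1}F^1\ot_{\pi_0B}\pi_{m-1}F^1 .
\]
The cofibre of $F^1(C/B)\to F^1$ is $F^1(A/C)$, which is $m$-connective. So by Corollary \ref{hur}(b), the images of the $\si_i$ generate $\pi_{m-1}F^1$. Thus $\partial\la_B$ is the image of a class
\[
q=\textstyle\sum_{i,j}q_{ij}\si_i\si_j\in\pi_{n-2}F^2(C/B),\qquad q_{ij}\in\pi_0B .
\]
The image of $q$ in $\pi_{n-2}B$ equals that of $\partial\la_B$, which is zero. So by \eqref{les}, $q=\partial\nu$ for some $\nu\in\pi_n\cE(C/B)$. The image of $\nu$ in $\pi_n\cE(A/B)$ differs from $\la_B$ by a class from $\pi_{n-1}B$. Adding this class to $\nu$, we may suppose that $\nu$ maps to $\la_B$.

We have $V(A/B)=\bigoplus_{i\ge m}V_i(A)$. Hence the value of $h(\la_B)$ at $x$ is the component of $h(\la)$ in $V_m(A)\ot V_m(A)$, which is nondegenerate. The $e_i$ map to a basis of $V_m(A)$, so \eqref{hessnu} shows that $Q+\ep Q^t$ is invertible at $x$. After localizing it is invertible. Finally \eqref{counthyp} holds, because exactly one of $i\le m$ and $n-i\le m-1$ is true. So after localizing, Lemma \ref{recog} identifies $(A,\la)$ with the Darboux form $(D(B,C,\nu),\la_\nu)$, which is minimal at $x$.
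\smallskip

\noindent{\bf Step 4: end of the proof of Theorem \ref{main}.}

\noindent Clearly (b) implies (c). For any Darboux form $(D,\la)$, the map $B\to D$ in Definition \ref{darb} is a skeleton, since $\bT_B[n]$ is $m$-connective. The class $\partial\la_B$ is zero if $n$ is odd, and is a sum of products by \eqref{quad} if $n$ is even. In both cases $w_B(\la)=0$. As the Wu locus is compatible with \'etale pullback, (c) implies (a). This proves (i). Step 1 now proves (ii), and (iii) follows from (b) and Proposition \ref{split}(a).
\smallskip

\noindent{\bf Step 5: proof of Theorem \ref{partial}.}

\noindent Take $B=B_j$, $C=B_{n-j-1}$ and $\ell=p$, localizing as in Step 1. Proposition \ref{conn}(b) applies with $a=j+1$ and $b=n-j$. We have $a+b=n+1$, and
\[
c(b)=\min(2n-2j,\,n-j+2p-2)\ge n .
\]
So $K(C/B)\to K(A/B)$ has $(n-1)$-connective cofibre. Next, $F^1(C/B)\to F^1(A/B)$ is a map of $j$-connective modules with $(n-j-1)$-connective cofibre, so its tensor square has $(n-1)$-connective cofibre. The same is therefore true of $F^2(C/B)\to F^2(A/B)$. Hence $\cE(C/B)\to\cE(A/B)$ has $(n+1)$-connective cofibre, and $\la_B$ lifts to some $\nu\in\pi_n\cE(C/B)$.

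Condition \eqref{counthyp} holds as before, so Lemma \ref{recog} applies. At $x$, the Hessian $h(\nu)$ is the part of $h(\la)$ on $V(C/B)=\bigoplus_{j<i<n-j}V_i(A)$. So $\nu$ is nondegenerate at $x$, and hence everywhere after localizing.\qed

\section{Failure of the Darboux theorem in small characteristic}
\label{s6}

In this section we work in the animated setting, and $R=\K$ is a field of characteristic $p>0$.

\subsection{Background on homotopy operations}

Write $S_a=\Sym_\K(\K[a])$, with generator $z\in\pi_aS_a$. For $a\ge2$, equation \eqref{doldthom} gives
\[
\pi_{a+2p-2}S_a\cong H_{a+2p-2}\bigl(K(\Z,a);\K\bigr)\ne0 .
\]
Indeed, the Steenrod operation $P^1$ (or $Sq^2$, if $p=2$) is nonzero on the fundamental class of $K(\Z,a)$, because it is nonzero on the generator of $H^a(\Sigma^{a-2}\mathbb{CP}^p;\mathbb F_p)$.

Fix a nonzero class $P(z)\in\pi_{a+2p-2}S_a$. As $S_a$ is free, this defines a natural operation $P:\pi_aA\to\pi_{a+2p-2}A$ on $\K$-algebras $A$. It is nonzero on the generator of $S_a\ot_\K\ka$ for every field $\ka\supset\K$.

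Suppose $a\ge2p-1$, and put $G_a=S_a\dq(P(z))$. There is a cofibre sequence
\[
G_a[a]\xrightarrow{\ \dd z\ }\bL_{G_a}\longrightarrow G_a[a+2p-1].
\]
Its extension class lies in $\pi_{2p-2}G_a$, which is zero as $0<2p-2<a$. So $\bL_{G_a}$ is free on $\dd z$ and a class $\theta$ of degree $a+2p-1$.

\subsection{The second main result}

The next theorem shows that the bounds in Theorems \ref{main} and \ref{partial} cannot be improved for any prime.

\begin{thm}
\label{counter}
Let $-k=n\ge4p-2$. There is an affine derived $\K$-scheme $\bX$ of finite presentation and even virtual dimension, with an exact $k$-shifted symplectic structure $\la$ and a $\K$-point $o$, such that no \'etale neighbourhood of $o$ has an \'etale map to
\begin{itemize}
\item[\bf(a)] a critical locus $\Spec\Crit(B,f)$, for any $B,f$ as in Definition \ref{push}, which identifies $h(\la)$ with $h(\la_f)$ at $o$;
\item[\bf(b)] $\Spec D(B,C,\nu)$, with $C$ of standard form of height $\le n-2p$; or
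\item[\bf(c)] $\Spec D$, for a Darboux form $D$ of degree $k$.
\end{itemize}
\end{thm}

Part (a) involves only the underlying $2$-form at $o$, and (b), (c) involve only the derived scheme. So the failure cannot be repaired by changing the primitive $\la$, or by working with closed or infinitesimal forms. By Theorem \ref{main}, $o\in\Wu(\la)$.

The exactness hypothesis cannot be dropped either, for any $k$ and $p$.

\begin{prop}
\label{nonexact}
For every $k<0$ there is a derived $\K$-scheme with a $k$-shifted symplectic form which is not exact on any nonempty \'etale chart.
\end{prop}

\subsection{Proof of Theorem \ref{counter}}

Put $a_1=2p-1$ and $a_2=n-2p+1$. Then $a_1+a_2=n$, and $a_2\ge2p-1$ by hypothesis. Let
\[
A=G_{a_1}\ot G_{a_2}\ot S_{n-4p+2}\ot S_0 ,
\]
and call the generators $z$ of the four factors $z_1,z_2,t_1,t_2$. Let $o$ be the point where they all vanish. We have $P(z_1)=P(z_2)=0$. The module $\bL_A$ is free on the six classes $\dd z_i,\dd t_i,\theta_i$ for $i=1,2$, where $\theta_1$ has degree $4p-2$ and $\theta_2$ has degree $n$. Define
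\[
\la=z_2\,\dd z_1+t_1\theta_1+t_2\theta_2\in\pi_n\cE(A/\K).
\]
By \eqref{leibniz}, the Hessian of $\la$ at $o$ is
\begin{equation}
\pm\dd z_1\ot\dd z_2\pm\dd z_2\ot\dd z_1+\textstyle\sum_{i=1}^2(\pm\dd t_i\ot\theta_i\pm\theta_i\ot\dd t_i).
\label{hessex}
\end{equation}
This is nondegenerate, so $\la$ is symplectic on an affine open neighbourhood $\bX$ of $o$.

Let $\Spec\tilde A$ be an \'etale neighbourhood of $o$, with residue field $\ka$ at the marked point. Suppose $\tilde A$ is also \'etale over some $D=D(B,C,\nu)$. Then $V(D)\cong V(\tilde A)$ has the basis $\dd z_i,\dd t_i,\theta_i$. We claim that
\begin{equation}
\dd z_1,\ \dd z_2\in\Lambda:=\ker\bigl(V(D)\to V(D/C)\bigr).
\label{claim}
\end{equation}
The point $D\to\ka$ is a null-homotopy of $\mu$ over $\ka$. It identifies $D\ot_C\ka$ with the augmented algebra $\Sym_\ka(W)$, where $W=\ka\ot_B\bT_B[n]$, so that $\pi_*W=V(D/C)$. Suppose $\dd z_i$ has nonzero image in $\pi_{a_i}W$, and choose a linear map $W\to\ka[a_i]$ sending this image to $1$. We obtain a map of $\K$-algebras $D\to S:=S_{a_i}\ot_\K\ka$ lifting the point. As $\pi_0S=\ka$, it extends to $\tilde A\to S$ by (C). The image of $z_i$ in $\pi_{a_i}S=\ka z$ has differential $\dd z$, so it equals $z$. Thus $P(z_i)=0$ maps to $P(z)\ne0$. This contradiction proves \eqref{claim}.

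In case (a) we have $C=B$, and $h^\sharp(\Lambda^\perp)=\Lambda$ by Proposition \ref{crit}. By \eqref{claim}, the functional $(h^\sharp)^{-1}(\dd z_1)$ lies in $\Lambda^\perp$, and so vanishes on $\dd z_2$. But by \eqref{hessex} its value on $\dd z_2$ is $\pm1$. This proves (a).

In case (b) we have $V_{a_2}(C)=0$, so $V_{a_2}(D)\to V_{a_2}(D/C)$ is injective. This contradicts \eqref{claim}.

In case (c), $C$ has height $\le\lfloor n/2\rfloor$, where $C=B$ if $n$ is odd. If $n\ge4p-1$, then $\lfloor n/2\rfloor\le n-2p$, so (b) applies. Suppose $n=4p-2$. Comparing Euler characteristics gives $r\equiv\dim V(D)=6\bmod2$, so $r$ is even. By Proposition \ref{split}, after refining the \'etale neighbourhood we may suppose that $D=\Crit(B',f)$, with $B'$ of height $\le m<n$. Apply \eqref{claim} with $B=C=B'$. As $V_0(D/B')\cong V_n(B')^*=0$, the space $\Lambda$ contains $\dd t_1$ and $\dd t_2$, which both have degree $0$, as well as $\dd z_1$ and $\dd z_2$. But $\dim\Lambda=3$ by Proposition \ref{crit}. This proves (c).\qed

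\subsection{Proof of Proposition \ref{nonexact}}

The derived de Rham complex $\dR(S_n)$ is graded by weight in the generator $z$, and in each weight its Hodge filtration is finite. For an $\mathbb F_p$-vector space $E$, the Cartier isomorphism shows that the weight $p$ part of the de Rham complex of $\Sym E$ has $H^0\cong H^1\cong E$, naturally in $E$, and no other cohomology. Apply this degreewise to a simplicial model of $\mathbb F_p[n]$, and extend scalars to $\K$. For the weight $p$ part we obtain a fibre sequence
\[
\K[n]\longrightarrow\dR(S_n)_{p}\longrightarrow\K[n-1].
\]
So there is a nonzero class $\eta\in\pi_{n-1}\dR(S_n)_p$. Since $\pi_{n-1}\Sym^p(\K[n])=0$, we may lift $\eta$ to $F^1\dR(S_n)$. On $\Spec(\K[t]\ot S_n)$ define a closed $2$-form of degree $k$ by
\[
\omega=\dd(z\,\dd t)+t^{p-1}\dd t\cdot\eta .
\]
The underlying $2$-form of the second term vanishes at $t=0$, so $\omega$ is symplectic on a neighbourhood of this point.

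An affine \'etale chart has the form $\Spec(O\ot S_n)$, with $O$ \'etale over $\K[t]$. Its completed de Rham complex projects to the weight $p$ part $\Omega^\bullet_O\ot\dR(S_n)_p$, and there $\omega$ has the class $[t^{p-1}\dd t]\ot\eta$. If $O\ne0$, then $[t^{p-1}\dd t]\ne0$ in $H^1(\Omega_O^\bullet)$ by the Cartier isomorphism. So $\omega$ is not exact on the chart.\qed

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{An1} B. Antieau, \emph{Filtrations and cohomology I: crystallization}, arXiv:2511.01567, 2025.

\bibitem{An3} B. Antieau, \emph{Filtrations and cohomology III: cohomology of $E_\infty$ rings}, arXiv:2512.15509, 2025.

\bibitem{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi and D. Joyce, \emph{A `Darboux Theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015), 1287--1359. arXiv:1312.0090.

\bibitem{BG} E. Bouaziz and I. Grojnowski, \emph{A $d$-shifted Darboux theorem}, arXiv:1309.2197, 2013.

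\bibitem{BBJ} C. Brav, V. Bussi and D. Joyce, \emph{A Darboux theorem for derived schemes with shifted symplectic structure}, J. Amer. Math. Soc. 32 (2019), 399--443. arXiv:1305.6302.

\bibitem{Cartan} H. Cartan, \emph{Alg\`ebres d'Eilenberg--MacLane et homotopie}, S\'eminaire Henri Cartan 7, 1954--55.

\bibitem{DT} A. Dold and R. Thom, \emph{Quasifaserungen und unendliche symmetrische Produkte}, Ann. of Math. 67 (1958), 239--281.

\bibitem{Fu} J. Fu, \emph{$(-1)$-Shifted Darboux theorem of derived schemes in characteristic $p>2$}, arXiv:2511.12584, 2025.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem{HHR} B. Hennion, J. Holstein and M. Robalo, \emph{Gluing invariants of Donaldson--Thomas type, Part I: the Darboux stack}, arXiv:2407.08471, 2024.

\bibitem{JS} D. Joyce and P. Safronov, \emph{A Lagrangian Neighbourhood Theorem for shifted symplectic derived schemes}, Ann. Fac. Sci. Toulouse Math. 28 (2019), 831--908. arXiv:1506.04024.

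\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{SAG} J. Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013), 271--328. arXiv:1111.3209.

\bibitem{Park} H. Park, \emph{Shifted symplectic pushforwards}, arXiv:2406.19192, 2024.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}
\end{document}
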